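\documentclass[a4paper,11pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Ent}{Ent}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}

\begin{document}

\title[Scalar curvature and stability of large blowups]{Scalar curvature and asymptotic Chow stability of blowups beyond the adiabatic limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The blowup of an $n$-dimensional polarized manifold $(M,A)$ at $r$ points is studied with the polarizations $\pi^*A-\varepsilon E$, where $\varepsilon$ is not assumed to be small. The points are required to have maximal Seshadri constant, as do transverse complete intersections and large very general sets.

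\noindent If $c_1(A)$ contains a K\"ahler--Einstein metric and $r$ is large, it is shown that every one of these polarizations admits a constant scalar curvature K\"ahler metric and is asymptotically Chow stable. For an arbitrary $(M,A)$ the same conclusion holds as soon as $r\varepsilon^{n-1}$ is large, and the exceptional divisors may take up any fixed fraction of the volume. The lower bound on $\varepsilon$ is not needed when $(M,A)$ has constant scalar curvature and discrete automorphism group.
\end{abstract}

\maketitle

\section{Introduction}

Blowing up points is one of the few general ways of producing constant scalar curvature K\"ahler (cscK) metrics. Let $(M,A)$ be a polarized manifold of dimension $n\geq 2$, let $\pi:\tilde M\to M$ be its blowup at distinct points $p_1,\dots,p_r$, with exceptional divisor $E=E_1+\dots+E_r$, and set
$$L_\varepsilon=\pi^*A-\varepsilon E .$$
Arezzo and Pacard proved that if $c_1(A)$ is a cscK class then so is $c_1(L_\varepsilon)$ for small $\varepsilon$, under conditions on the points when $M$ has holomorphic vector fields \cite{AP06,AP09}. The relation with K-stability was worked out by Stoppa \cite{Sto10}, Sz\'ekelyhidi \cite{Sze15}, and Dervan and Sektnan \cite{DS21}. These results concern the adiabatic limit, in which the points are fixed and $\varepsilon\to0$. Della Vedova and Zuddas \cite{DVZ12} computed the Chow weights of $\mathbb C^*$-actions on a blowup for polarizations of every size, and found that a cscK blowup can be asymptotically Chow unstable.

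Much less is known about existence when $\varepsilon$ is not small. Sj\"ostr\"om Dyrefelt has shown that every projective variety is birational to a cscK manifold, and that every projective surface has a cscK class after blowing up enough points \cite{SD26}. Explicit intervals of cscK classes on crepant resolutions of some Fano varieties are found in \cite{Cre26}. Here we ask whether \emph{all} the polarizations $L_\varepsilon$ are cscK.

Since $L_\varepsilon^n=A^n-r\varepsilon^n$, the class $L_\varepsilon$ can be ample only if $\varepsilon$ is less than
$$R=(A^n/r)^{1/n}.$$
We call the set of points \emph{maximal} if $L_R$ is nef, that is, if $L_\varepsilon$ is ample for all $0<\varepsilon<R$. The $k^nA^n$ points in which $n$ members of $|kA|$ meet transversally form a maximal set, because $k\pi^*A-E$ is base point free. By the recent solution of the Nagata--Biran--Szemberg conjecture, $r$ very general points form a maximal set for every sufficiently large $r$ \cite{OAIa,OAIb} (see also \cite{Exp26}). That theorem supplies examples, and it is not used in the proofs of the three theorems below.

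Our first result (section \ref{sec::KE}) answers the question when the canonical class is proportional to the polarization.

\begin{thm}\label{thm::A}
Let $(M,A)$ be K-semistable, with $K_M$ numerically a multiple of $A$. There is $r_0$ such that, for every maximal set of $r\geq r_0$ points and every rational $0<\varepsilon<R$, the polarized manifold $(\tilde M,L_\varepsilon)$ is cscK and asymptotically Chow stable.
\end{thm}

This applies to all polarized K\"ahler--Einstein manifolds. The semistability hypothesis is necessary, since otherwise $L_\varepsilon$ is K-unstable for small $\varepsilon$ \cite{Sto10}. For projective space we get, using \cite{OAIa,OAIb}, the following

\begin{cor}
Let $\tilde M$ be the blowup of $\mathbb P^n$ at $r\geq r_0(n)$ very general points, and let $d,m$ be positive integers. The class of $\pi^*\mathcal O(d)-mE$ contains a cscK metric if and only if $d^n>rm^n$.
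\end{cor}

Next (section \ref{sec::gen}) we drop every assumption on the base.

\begin{thm}\label{thm::B}
Let $(M,A)$ be any polarized manifold and let $0<f<1$. There are $W$ and $r_0$ such that, for every maximal set of $r\geq r_0$ points and every rational $\varepsilon>0$ with
$$r\varepsilon^{n-1}\geq W\qquad\text{and}\qquad r\varepsilon^n\leq fA^n,$$
the polarized manifold $(\tilde M,L_\varepsilon)$ is cscK and asymptotically Chow stable.
\end{thm}

The first condition only excludes $\varepsilon/R=O(r^{-1/n(n-1)})$. Thus, whatever $(M,A)$ is, the cscK polarizations fill a proportion of the ample interval which tends to one as $r\to\infty$. When the base is cscK we can also reach the range of Arezzo and Pacard.

\begin{thm}\label{thm::C}
If $(M,A)$ is cscK, then Theorem \ref{thm::B} holds with any prescribed $W>0$. If moreover $\Aut(M,A)$ is discrete, it holds with $W=0$.
\end{thm}

Here $\Aut(M,A)$ is taken modulo scalars. We do not compute $r_0$. When $K_M$ is not proportional to $A$ two ranges remain open: the one where the volume of $L_\varepsilon$ tends to zero and, in the presence of vector fields, the one where $r\varepsilon^{n-1}$ tends to zero.

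The proofs are algebraic and verify the divisorial stability of Boucksom and Jonsson (section \ref{sec::div}). For a maximal set, the sections of the powers of $A$ are asymptotically the same thing as $r$ independent jets. Hence a filtration of $L_\varepsilon$ gives $r$ concave functions $g_i(x)$, the mean weights of the jets of order $x$ at $p_i$. The exceptional divisors can destabilize only where these functions increase, and they do so at the rate $(n-1)g_i'$, where $n-1$ is the discrepancy of $E$. The main point (section \ref{sec::jets}) is an extension lemma which shows that such an increase costs entropy at the rate $ng_i'$. Where the $g_i$ decrease the exceptional divisors stabilize, and we show that they must decrease when the entropy is bounded (section \ref{sec::beta}).

\section{Acknowledgments}

Several ideas used below are due to others. The convex bodies of section \ref{sec::jets} are Trusiani's multipoint Okounkov bodies \cite{Tru21}, and the functions on them are concave transforms in the sense of Boucksom and Chen \cite{BC11} and Witt Nystr\"om \cite{WN14}. Slicing a linear series along a divisor and applying adjunction is the method of Abban and Zhuang \cite{AZ22}. Shifting a filtration by the log discrepancy is an algebraic form of Demailly's regularization, and it is used to approximate the entropy by Darvas and Zhang \cite{DZ25}.

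\section{Divisorial stability}\label{sec::div}

Let $X$ be a projective manifold of dimension $n$. A divisorial valuation is $v=t\ord_F$, with $F$ a prime divisor over $X$ and $t\in\mathbb Q_{\geq0}$. We write $a_X(v)$ for its log discrepancy. Fix finitely many such valuations $(v_j)_{j\in J}$. For an ample $\mathbb Q$-line bundle $L$ and $c\in\mathbb R^J$, the \emph{weight} of $s\in H^0(X,mL)$ is
$$w_c(s)=\min_j\,\bigl(v_j(s)+mc_j\bigr).$$
Let $T$ be the supremum of $w_c(s)/m$ over all $m$ and all $s\neq0$, and put
$$V(L,c,\lambda)=\lim_{m\to\infty}\frac{n!}{m^n}\dim\{s: w_c(s)\geq m\lambda\},\qquad q(\lambda)=1-\frac{V(L,c,\lambda)}{L^n}.$$
The mean weight is
$$S(L,c)=T-\int_{-\infty}^Tq(\lambda)\,d\lambda .$$
For $\lambda<T$ we have $V(L,c,\lambda)=\vol(P_\lambda)$ for a big class $P_\lambda$ on a smooth model of $X$ containing the divisors of the $v_j$. It is obtained from the pull-back of $L$ by subtracting the effective divisor which imposes the conditions $v_j\geq\lambda-c_j$. The coefficients of this divisor are convex in $\lambda$.

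\begin{defn}
The \emph{energy} of a probability measure $\mu=\sum_j\mu_j\delta_{v_j}$ is
\begin{equation}\label{eq::energy}
\|\mu\|_L=\sup_{c\in\mathbb R^J}\Bigl(S(L,c)-\sum_j\mu_jc_j\Bigr),
\end{equation}
and $c$ is \emph{optimal} for $\mu$ if it attains the supremum. We set
$$\Ent_X(\mu)=\sum_j\mu_ja_X(v_j),\qquad \beta(\mu)=\Ent_X(\mu)+\nabla_{K_X}\|\mu\|_L,$$
where $\nabla_Z\|\mu\|_L$ is the derivative of $\|\mu\|_{L+tZ}$ at $t=0$. The pair $(X,L)$ is \emph{divisorially stable} if there is $\delta>0$ such that $\beta(\mu)\geq\delta\|\mu\|_L$ for all such measures.
\end{defn}

In \cite{BJ23} the supremum is taken over continuous functions on the Berkovich space. This gives the same number, as one sees by restricting a function to the $v_j$ in one direction, and by using the Fubini--Study functions of $w_c$ in the other. If all the $\mu_j$ are positive an optimal $c$ exists, because $S(L,c)\leq\min_jc_j+\mathrm{const}$.

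\begin{thm}\label{thm::known}
With the notation above the following hold.
\begin{enumerate}
\item {\rm(\cite{BJ23})} The energy is positive unless $\mu$ is the Dirac mass at the zero valuation. It extends to a $C^1$ function on the ample cone, homogeneous of degree one, and $|\nabla_Z\|\mu\|_L|\leq C\|\mu\|_L$ with $C$ independent of $\mu$.
\item {\rm(\cite{BJ23,Li22,CC21})} If $(X,L)$ is divisorially stable, then it is cscK and $\Aut(X,L)$ is discrete. Hence it is asymptotically Chow stable \cite{Don01}.
\item {\rm(\cite{BJ25}, see also \cite{DZ25,Tru26})} If $(X,L)$ is cscK, then $\beta\geq0$. If moreover $\Aut(X,L)$ is discrete, then $(X,L)$ is divisorially stable.
\end{enumerate}
\end{thm}

The third statement is needed only for Theorem \ref{thm::C}.

\begin{lem}\label{lem::general}
Let $c$ be optimal for $\mu$, and let $Z$ be a divisor such that $CL\pm Z$ are nef. Then
\begin{equation}\label{eq::derivative}
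\nabla_Z\|\mu\|_L=\int_{-\infty}^T\frac{d}{dt}\Big|_{t=0}\frac{V(L+tZ,c,\lambda)}{(L+tZ)^n}\,d\lambda,
\end{equation}
and the integrand is at most $2nCq(\lambda)$ in absolute value. Moreover, if $\tau_j$ is the supremum of $v_j(s)/m$ over nonzero $s\in H^0(X,mL)$, then
\begin{equation}\label{eq::small}
\lambda-c_j\leq q(\lambda)^{1/n}\tau_j\qquad\text{for all }\lambda<T.
\end{equation}
\end{lem}

\begin{proof}
The volume is locally Lipschitz, and at a big class $P$ its derivative along $Z$ is $nZ\cdot\langle P^{n-1}\rangle$ \cite{BFJ09}. Also $T$ depends continuously on $L$. So the right hand side of \eqref{eq::derivative} is the derivative of $S(L+tZ,c)$. By \eqref{eq::energy} the function $S(L+tZ,c)-\sum\mu_jc_j$ touches $\|\mu\|_{L+tZ}$ from below at $t=0$, which proves \eqref{eq::derivative}.

The curve class $\Gamma=L^{n-1}-\langle P_\lambda^{n-1}\rangle$ is nonnegative on nef classes, and $L\cdot\Gamma\leq L^n-\vol(P_\lambda)=qL^n$. Hence $|Z\cdot\Gamma|\leq CqL^n$. The integrand equals $n(q\,Z\cdot L^{n-1}-Z\cdot\Gamma)/L^n$, and the bound follows.

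For \eqref{eq::small} we may assume $\lambda>c_j$. Then $v_j\neq0$, since otherwise $c_j\geq T$. Take the Okounkov body of $L$ for a flag starting with the divisor of $v_j$ \cite{LM09}. On it $v_j$ is a linear function with range $[0,\tau_j]$. A homothety centred at a zero of this function shows that the part where $v_j\leq\lambda-c_j$ has relative volume at least $((\lambda-c_j)/\tau_j)^n$. That relative volume is at most $q(\lambda)$.
\end{proof}

\section{Weights of jets}\label{sec::jets}

From now on $\{p_1,\dots,p_r\}$ is a maximal set. We fix two constants which depend only on $(M,A)$. The first is a positive integer $\kappa$ such that $\kappa A+K_M$ is ample and $\kappa A-K_M-nA_0$ is very ample, for some very ample $A_0$. The second is the global log canonical threshold $\alpha>0$ of $A$, so that
\begin{equation}\label{eq::alpha}
v(s)\leq m\,a_M(v)/\alpha\qquad\text{for all }v\text{ and all }0\neq s\in H^0(M,mA).
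\end{equation}
We put $a_j=a_M(v_j)$. Since $K_{\tilde M}=\pi^*K_M+(n-1)E$, we have
\begin{equation}\label{eq::discrepancy}
a_j=a_{\tilde M}(v_j)+(n-1)v_j(E)\geq v_j(E).
\end{equation}
We regard $H^0(\tilde M,mL_x)$ as the subspace of $H^0(M,mA)$ of sections vanishing to order at least $mx$ at every $p_i$. The weight $w_b$ on $H^0(M,mA)$ restricts on it to the weight $w_c$ with $c_j=b_j+xv_j(E)$.

Choose local coordinates $z$ at each point. For $0\neq s\in H^0(M,mA)$, let $\ell$ be the least of its orders at the points, and let $i$ be the first index at which this order is attained. Let $z^\gamma$ be the lexicographically smallest monomial in the Taylor term of degree $\ell$ of $s$ at $p_i$. We call $(i,\gamma)$ the \emph{leading index} of $s$, and we write $|\gamma|=\gamma_1+\dots+\gamma_n=\ell$. Let $w_i^b(m,\gamma)$ be the largest weight $w_b(s)$ of a section of $mA$ with leading index $(i,\gamma)$.

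\begin{lem}\label{lem::transform}
There are bounded concave functions $G_i^b$ on the simplex $\Sigma=\{u\in\mathbb R^n_{\geq0}:|u|\leq R\}$ with the following properties.
\begin{enumerate}
\item $w_i^b(m,\gamma)/m\leq G_i^b(\gamma/m)$, and $w_i^b(m,\gamma)/m\to G_i^b(u)$ when $m\to\infty$ and $\gamma/m$ tends to an interior point $u$.
\item For rational $0\leq x<R$, the limit distribution of the normalized weights on $H^0(\tilde M,mL_x)$ is the law of $G_i^b(u)$, where $i$ is uniform in $\{1,\dots,r\}$ and $u$ is uniform in $\Sigma\cap\{|u|\geq x\}$.
\item As a function of $b$, $G_i^b(u)$ is concave and nondecreasing, and it commutes with the addition of constants.
\end{enumerate}
\end{lem}

\begin{proof}
If $(i,\gamma)$ is a leading index in degree $m$, then
$$0\leq(m\pi^*A-|\gamma|E)\cdot L_R^{n-1}=rR^{n-1}(mR-|\gamma|),$$
so $\gamma/m\in\Sigma$. Conversely, if $\ell\leq(m-\kappa)R-n$, then $H^1(\tilde M,m\pi^*A-(\ell+1)E)=0$ by Kawamata--Viehweg vanishing. In that case every $(i,\gamma)$ with $|\gamma|=\ell$ is a leading index.

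The product of sections with leading indices $(i,\gamma)$ and $(i,\gamma')$ has leading index $(i,\gamma+\gamma')$. So $w_i^b$ is a superadditive, linearly bounded function on a semigroup with Okounkov body $\Sigma$. Let $G_i^b$ be the least upper semicontinuous concave function satisfying the inequality in (1). The convergence in (1) is the basic property of this envelope \cite{WN14,BC11}.

The leading indices, ordered by $(|\gamma|,i,\gamma)$, define a complete flag of $H^0(M,mA)$ which contains $H^0(\tilde M,mL_x)$. In a basis adapted both to this flag and to the weight filtration, the element with leading index $(i,\gamma)$ has weight $w_i^b(m,\gamma)$. Thus (2) follows from (1) by dominated convergence. Concavity in (3) follows by multiplying sections, and the rest is clear.
\end{proof}

For $0<x<R$ let $g_i^b(x)$ be the mean of $G_i^b$ on the slice $\Sigma\cap\{|u|=x\}$. It is a bounded concave function of $x$. The next proposition says that an increase of $b$ by the log discrepancies lowers the order of a jet by $n$ at no loss of weight.

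\begin{prop}\label{prop::extension}
Let $h_j=a_j-\kappa b_j$. If $N,\ell$ are integers with $n<\ell<NR$, and $m=N+\kappa$, then
$$m\,g_i^{b+h/m}\Bigl(\frac{\ell-n}{m}\Bigr)\geq N\,g_i^b\Bigl(\frac{\ell}{N}\Bigr).$$
\end{prop}

\begin{proof}
Let $\mathbf 1=(1,\dots,1)$. We first show that every $\gamma\in\mathbb Z^n_{>0}$ with $|\gamma|=\ell$ satisfies
\begin{equation}\label{eq::shift}
m\,G_i^{b+h/m}\Bigl(\frac{\gamma-\mathbf 1}{m}\Bigr)\geq N\,G_i^b\Bigl(\frac{\gamma}{N}\Bigr).
\end{equation}
For $k$ large take $s\in H^0(M,kNA)$ with leading index $(i,k\gamma)$ and the largest possible weight. It is a section of $kQ$, where $Q=N\pi^*A-\ell E$ is ample on $\tilde M$. Its restriction to $E_i=\mathbb P^{n-1}$ is a form $\phi$ of degree $k\ell$ with smallest monomial $z^{k\gamma}$. Fix a rational $0<\delta<1/\ell$, put $t=(1-\delta)/k$, and let $\Delta\equiv(1-\delta)Q$ be $t$ times the divisor of $s$ as a section of $kQ$.

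We claim that the multiplier ideal $\mathcal J(\mathbb C^n,\phi^t)$ contains a form $\psi$ with smallest monomial $z^{\gamma-\mathbf 1}$. Choose $d\in\mathbb Z^n_{>0}$ which induces the lexicographic order on the monomials of degree $k\ell$ and on those of degree $\ell-n$. The polynomial
$$\Phi(z,y)=y^{-d\cdot k\gamma}\,\phi(y^{d_1}z_1,\dots,y^{d_n}z_n)$$
restricts on $y=0$ to a multiple of $z^{k\gamma}$, and the multiplier ideal of $(z^{k\gamma})^t$ is generated by $z^{\gamma-\mathbf 1}$. By the restriction theorem \cite[Theorem 9.5.1]{Laz04} there is $\Psi\in\mathcal J(\mathbb C^{n+1},\Phi^t)$ with $\Psi(z,0)=z^{\gamma-\mathbf 1}$. This ideal is homogeneous for the degree in $z$, and for the grading in which $z_l$ has degree $d_l$ and $y$ has degree $-1$. So we may take $\Psi$ homogeneous for both. The family is trivial over $y\neq0$, hence $\psi=\Psi(z,1)$ has the required properties. It defines a section of $(K_{E_i}+Q|_{E_i})\otimes\mathcal J(E_i,\Delta|_{E_i})$.

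Now we extend $\psi$. Let $\rho:Y\to\tilde M$ be a log resolution of $E_i+\Delta$ containing the divisors of the $v_j$, and let $E'$ be the strict transform of $E_i$. As $Q-\Delta$ is ample, Kawamata--Viehweg vanishing gives $H^1(Y,K_Y+\rho^*Q-\lfloor\rho^*\Delta\rfloor)=0$. Therefore $\psi$ extends from $E'$ to a section of $K_Y+E'+\rho^*Q-\lfloor\rho^*\Delta\rfloor$. This is a section $\tilde s$ of
$$K_{\tilde M}+E_i+Q=\pi^*(K_M+NA)-(\ell-n+1)E+E_i$$
such that $v_j(\tilde s)\geq v_j(\Delta)+v_j(E_i)-a_{\tilde M}(v_j)$ for all $j$. The corresponding section $s'$ of $K_M+NA$ has initial form $\psi$ at $p_i$, and order greater than $\ell-n$ at the other points. Since $v_j(\Delta)\geq tv_j(s)-\ell v_j(E)$, we get from \eqref{eq::discrepancy}
$$v_j(s')=v_j(\tilde s)+(\ell-n+1)v_j(E)-v_j(E_i)\geq tv_j(s)-a_j.$$
Multiply $s'$ by a section of $\kappa A-K_M$ which vanishes at none of the points. We obtain a section of $mA$ with leading index $(i,\gamma-\mathbf 1)$. As $mb_j+h_j=Nb_j+a_j$, its weight for $b+h/m$ is at least $\min_j(tv_j(s)+Nb_j)$. Letting $\delta\to0$ and then $k\to\infty$ proves \eqref{eq::shift}.

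It remains to average \eqref{eq::shift} over $\gamma$. Let $y$ be uniform in the standard simplex $\{y\geq0,\ |y|=1\}$. Given $y$, let $\gamma-\mathbf 1$ be multinomial with $\ell-n$ trials and probabilities $y$, so that its mean is $(\ell-n)y$. Given $\gamma$, the variable $y$ then has density proportional to $y^{\gamma-\mathbf 1}$, and so it has mean $\gamma/\ell$. Applying Jensen's inequality to each of these conditional laws, we find
$$g_i^{b+h/m}\Bigl(\frac{\ell-n}{m}\Bigr)\geq\mathbb E\,G_i^{b+h/m}\Bigl(\frac{\gamma-\mathbf 1}{m}\Bigr),\qquad \mathbb E\,G_i^b\Bigl(\frac{\gamma}{N}\Bigr)\geq g_i^b\Bigl(\frac{\ell}{N}\Bigr).$$
Together with \eqref{eq::shift} this gives the statement.
\end{proof}

\section{The $\beta$-invariant of the blowup}\label{sec::beta}

Let $L=L_\varepsilon$ with $0<\varepsilon<R$ rational. Taking $r$ large is the same as taking $R$ small, and we assume $R\leq1$. Let $\mu=\sum\mu_j\delta_{v_j}$ be a measure with positive masses and $\|\mu\|=\|\mu\|_L>0$. Choose an optimal $c$, normalized by adding a constant so that $T=0$. Then $c_j\leq0$ for all $j$, because a positive $c_j$ could be lowered to zero without changing any weight. Put
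$$b_j=c_j-\varepsilon v_j(E)\leq0,\qquad h_j=a_j-\kappa b_j\geq0,$$
$$S=S(L,c),\qquad H=\sum_j\mu_ja_j,\qquad D=-\sum_j\mu_jb_j,\qquad\omega=\frac{\varepsilon^{n-1}}{R^n}=\frac{r\varepsilon^{n-1}}{A^n}.$$
We have $\|\mu\|=S-\sum\mu_jc_j\leq S+D$. By \eqref{eq::alpha} every normalized weight is at most $H/\alpha-D$. Therefore
\begin{equation}\label{eq::basic}
0\leq-S\leq D,\qquad\|\mu\|\leq D\leq H/\alpha .
\end{equation}
So in order to prove divisorial stability it is enough to bound $\beta(\mu)/D$ from below.

From \eqref{eq::small}, \eqref{eq::alpha} and \eqref{eq::discrepancy} we get
\begin{equation}\label{eq::bj}
-b_j\leq-\lambda+\bigl(q(\lambda)^{1/n}/\alpha+R\bigr)a_j\qquad\text{for all }\lambda<0.
\end{equation}
Since $|\lambda|\,q(\lambda)\leq-S\leq D$, it follows for every $\eta>0$ that
\begin{equation}\label{eq::eta}
-b_j\leq\eta a_j+C_\eta D\quad\text{if }R\leq\eta/2,\qquad\text{where }C_\eta=\Bigl(\frac{2}{\alpha\eta}\Bigr)^n.
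\end{equation}

Let $\Omega=\{1,\dots,r\}\times(\varepsilon,R)$. We give it the probability measure which is uniform in $i$ and proportional to $x^{n-1}dx$, and we omit this measure from the integrals. Write $g(i,x)=g_i^b(x)$, and $g'$ for its derivative in $x$. By Lemma \ref{lem::transform} we have $g\leq0$ and $S=\int_\Omega g$. Finally set
$$\zeta(x)=\frac{R^n-x^n}{R^n-\varepsilon^n},\qquad\theta(x)=\Bigl(\frac{\varepsilon}{x}\Bigr)^{n-1}\zeta(x).$$
Both functions take values in $[0,1]$, and $\zeta$ is uniformly distributed on $[0,1]$. We omit $\pi^*$ from the directional derivatives.

\begin{prop}\label{prop::formula}
In the situation above $\nabla_E\|\mu\|=\sum_j\mu_jv_j(E)-\int_\Omega\theta g'$, and
\begin{equation}\label{eq::beta}
\beta(\mu)=H-(n-1)\int_\Omega\theta g'+\nabla_{K_M}\|\mu\|.
\end{equation}
\end{prop}

\begin{proof}
Let $\bar g=\frac1r\sum_ig_i^b$. By Lemma \ref{lem::transform} and \eqref{eq::energy},
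$$\frac{n}{R^n-x^n}\int_x^R\bar g(y)y^{n-1}dy\leq\|\mu\|_{L_x}+\sum_j\mu_j\bigl(b_j+xv_j(E)\bigr),$$
with equality at $x=\varepsilon$. So the two sides have the same derivative there. That of the left hand side is $\frac{n\varepsilon^{n-1}}{R^n-\varepsilon^n}(S-\bar g(\varepsilon))$, which equals $\int_\Omega\theta g'$ after an integration by parts. This gives the first formula, and the second follows from \eqref{eq::discrepancy}.
\end{proof}

We measure how the entropy is distributed on $\Omega$ by the function
$$e(i,x)=\liminf_{m\to\infty}\,m\bigl(g_i^{b+h/m}(x)-g_i^b(x)\bigr)\geq0.$$
Optimality of $c$ gives $S(L,c+h/m)\leq S+\sum\mu_jh_j/m$. Hence, by Fatou's lemma,
\begin{equation}\label{eq::total}
\int_\Omega e\leq H+\kappa D.
\end{equation}

\begin{lem}\label{lem::two}
Almost everywhere on $\Omega$ we have
\begin{equation}\label{eq::up}
e\geq ng'.
\end{equation}
Moreover, for all $i$ outside a set of at most $rR^{1/2}$ indices and almost all $x$,
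\begin{equation}\label{eq::down}
-xg'\geq-g-R^{1/2}e.
\end{equation}
\end{lem}

\begin{proof}
Let $g_i^b$ be differentiable at $x$. Write $x$ as a convex combination of two consecutive numbers of the form $(\ell-n)/m$. The corresponding numbers $\ell/N$, where $N=m-\kappa$, lie within $O(1/m)$ of $x$, and the same combination of them is $x+(n+\kappa x)/N$. By concavity and Proposition \ref{prop::extension},
$$m\,g_i^{b+h/m}(x)\geq Ng+(n+\kappa x)g'+o(1).$$
Thus $e\geq(n+\kappa x)g'-\kappa g$. Since $g\leq0\leq e$, this proves \eqref{eq::up}.

For \eqref{eq::down} let $N_0=\lfloor R^{-1/2}\rfloor$ and $m_0=N_0+\kappa$. Since $T=0$, for every $\delta>0$ there is $s\in H^0(M,kA)$ with $w_b(s)\geq-\delta k$. Intersecting with $L_R^{n-1}$ gives $\sum_i\ord_{p_i}s\leq krR$. So the divisor $\Delta=\frac{N_0}{k}\operatorname{div}(s)$ has multiplicity less than one at all but at most $rR^{1/2}$ of the points. At the points of multiplicity less than one $\mathcal J(M,\Delta)$ is trivial, and $m_0A\otimes\mathcal J(M,\Delta)$ is globally generated \cite[Propositions 9.5.13 and 9.4.26]{Laz04}. Let $s_0$ be a section of this sheaf which vanishes at none of those points. From $v_j(s_0)\geq v_j(\Delta)-a_j$ we get $v_j(s_0)+m_0b_j+h_j\geq-N_0\delta$. The values of $v_j$ are discrete, so for $\delta$ small enough
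$$v_j(s_0)+m_0b_j+h_j\geq0\qquad\text{for all }j.$$

Suppose $s_0(p_i)\neq0$. Multiplication by $s_0^l$ maps $H^0(M,l(m-m_0)A)$ to $H^0(M,lmA)$ and preserves the leading indices $(i,\gamma)$. The weight of the product for $b+h/m$ is at least the weight of the original section for $b$. Letting $l\to\infty$ we obtain
$$g_i^{b+h/m}(x)\geq\Bigl(1-\frac{m_0}{m}\Bigr)\,g_i^b\Bigl(\frac{x}{1-m_0/m}\Bigr).$$
Hence $e\geq m_0(xg'-g)$, and \eqref{eq::down} follows because $m_0\geq R^{-1/2}$.
\end{proof}

By \eqref{eq::total} and \eqref{eq::up} we always have
\begin{equation}\label{eq::crude}
\int_\Omega\theta g'\leq\int_\Omega(g')^+\leq\frac{H+\kappa D}{n}.
\end{equation}
This will be enough when $H/D$ is large. In the other case we need to isolate the part of $\mu$ which makes $g$ increase. Let
$$\Omega'=\{g'>R^{-1/2}D\},\qquad\Omega''=\Omega\setminus\Omega',\qquad I=\int_{\Omega'}g',$$
so that the measure of $\Omega'$ satisfies
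\begin{equation}\label{eq::measure}
|\Omega'|\,D\leq R^{1/2}I.
\end{equation}
For $\hat b\in\mathbb R^J$ let $S'(\hat b)$ and $S''(\hat b)$ be the integrals of $g_i^{\hat b}(x)$ over the fixed sets $\Omega'$ and $\Omega''$. They are finite concave functions, and optimality says that $\mu$ is a supergradient of $S'+S''$ at $b$. By the sum rule for supergradients,
$$\mu=\mu'+\mu'',$$
where $\mu'$ and $\mu''$ are supergradients of $S'$ and $S''$ at $b$. By Lemma \ref{lem::transform}(3) they are nonnegative, and $\mu'$ has total mass $|\Omega'|$. We put $H'=\sum\mu_j'a_j$ and $H''=\sum\mu_j''a_j$.

\begin{prop}\label{prop::bounded}
For every $\Lambda>0$ there are $\delta_\Lambda,R_\Lambda>0$, depending only on $(M,A)$ and $\Lambda$, such that $R\leq R_\Lambda$ and $H\leq\Lambda D$ imply
$$H'\geq\Bigl(n-\frac14\Bigr)I\qquad\text{and}\qquad\int_\Omega\theta g'\leq I-\delta_\Lambda\,\omega D.$$
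\end{prop}

\begin{proof}
As in \eqref{eq::total} we have $\int_{\Omega'}e\leq\sum\mu_j'h_j$. By \eqref{eq::up}, \eqref{eq::eta} and \eqref{eq::measure},
$$nI\leq(1+\kappa\eta)H'+\kappa C_\eta R^{1/2}I.$$
With $\eta=1/(8n\kappa)$ and $R$ small this gives the first inequality.

For the second, note that $\int_\Omega\theta\leq n\varepsilon^{n-1}(R-\varepsilon)/(R^n-\varepsilon^n)\leq nR\omega$. Therefore
\begin{equation}\label{eq::plus}
\int_\Omega\theta\,(g')^+\leq I+nR^{1/2}\omega D.
\end{equation}
Let $\Omega_0\subset\Omega$ be the part on which \eqref{eq::down} holds. Since $\theta/x\geq\omega\zeta$, we get from \eqref{eq::down} and \eqref{eq::total}
\begin{equation}\label{eq::minus}
\int_\Omega\theta\,(g')^-\geq\omega\Bigl(\int_{\Omega_0}(-g)\zeta-R^{1/2}(\Lambda+\kappa)D\Bigr).
\end{equation}
Now take $\lambda=-D/2$ in \eqref{eq::bj} and average against $\mu$. If $R\leq1/(4\Lambda)$ we find
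$$q(-D/2)\geq q_0:=\Bigl(\frac{\alpha}{4\Lambda}\Bigr)^n.$$
By Lemma \ref{lem::transform}(2) the nonpositive variable $G_i^b(u)$, for $|u|\geq\varepsilon$, is at most $-D/2$ with probability at least $q_0$. The indices excluded in Lemma \ref{lem::two} have probability at most $R^{1/2}$, which we may assume is at most $q_0/4$. The event $\zeta(|u|)\leq q_0/4$ has probability $q_0/4$. Hence $\int_{\Omega_0}(-g)\zeta\geq q_0^2D/16$. For $R$ small, \eqref{eq::plus} and \eqref{eq::minus} give the statement with $\delta_\Lambda=q_0^2/32$.
\end{proof}

\section{Blowups of K\"ahler--Einstein manifolds}\label{sec::KE}

\begin{proof}[Proof of Theorem \ref{thm::A}]
Write $K_M\equiv-\sigma A$ and assume $|\sigma|R\leq1/2$. By homogeneity of the energy and Proposition \ref{prop::formula},
$$\nabla_A\|\mu\|=\|\mu\|+\varepsilon\nabla_E\|\mu\|=S+D-\varepsilon\int_\Omega\theta g'.$$
Thus
$$\beta(\mu)=H-\sigma(S+D)-(n-1-\sigma\varepsilon)\int_\Omega\theta g',$$
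where $0\leq S+D\leq D$ and $\frac12\leq n-1-\sigma\varepsilon\leq n-\frac12$. By \eqref{eq::crude} we get $\beta(\mu)\geq H/(2n)-(\kappa+|\sigma|)D$. Put $\Lambda=2n(\kappa+|\sigma|+1)$. If $H\geq\Lambda D$, then $\beta(\mu)\geq D$.

Suppose now $H\leq\Lambda D$. For $R$ small Proposition \ref{prop::bounded} gives $H\geq H'\geq(n-\frac14)I$ and
\begin{equation}\label{eq::KE}
\beta(\mu)\geq H-\sigma(S+D)-\Bigl(n-\frac12\Bigr)I+\frac{\delta_\Lambda}{2}\,\omega D.
\end{equation}
If $\sigma\leq\delta_\Lambda\omega/4$, and in particular if $\sigma\leq0$, it follows that $\beta(\mu)\geq\delta_\Lambda\omega D/4$.

In the remaining case $M$ is Fano and $\omega<4\sigma/\delta_\Lambda$. For $R$ small we then have $\varepsilon\omega\leq1/2$. We split
$$H-\sigma(S+D)=\sum_j\mu_j'\bigl(a_j-\sigma(S-b_j)\bigr)+\sum_j\mu_j''\bigl(a_j-\sigma(S-b_j)\bigr).$$
In the first sum we use $S\leq0$, \eqref{eq::eta} with $\eta=1/(8n\sigma)$, and \eqref{eq::measure}. For $R$ small this sum is at least
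$$\Bigl(1-\frac1{8n}\Bigr)H'-\sigma C_\eta R^{1/2}I\geq\Bigl(n-\frac12\Bigr)I.$$
In the second sum we use K-semistability. By the criterion of Fujita and Li \cite{Fuj19,Li17}, the mean value of $v_j$ on the section ring of $A$ is at most $a_j/\sigma$. Now $S-b_j$ is at most the mean value of $v_j$ on the subspaces $H^0(\tilde M,mL)\subset H^0(M,mA)$, whose relative dimension tends to $L^n/A^n=1-\varepsilon\omega$. As $v_j\geq0$, we obtain
$$\sigma(S-b_j)\leq\frac{a_j}{1-\varepsilon\omega}\leq(1+2\varepsilon\omega)a_j.$$
So the second sum is at least $-2R\Lambda\omega D$, and for $R$ small \eqref{eq::KE} gives again $\beta(\mu)\geq\delta_\Lambda\omega D/4$.

All the conditions imposed on $R$ depend only on $(M,A)$. Under them we have shown that $\beta(\mu)\geq\min(1,\delta_\Lambda\omega/4)\|\mu\|$ for every $\mu$, and Theorem \ref{thm::known} concludes the proof.
\end{proof}

\begin{ex}
Let $\tilde M$ be the blowup of $\mathbb P^n$ at the $k^n$ points $(1:z_1:\dots:z_n)$ with $z_1^k=\dots=z_n^k=1$. These points are a transverse complete intersection, so they form a maximal set with $R=1/k$. For $k$ large, $\pi^*\mathcal O(d)-mE$ is therefore cscK and asymptotically Chow stable whenever it is ample, namely for all $d>km>0$. This example does not depend on \cite{OAIa,OAIb}.
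\end{ex}

\section{Blowups of arbitrary polarized manifolds}\label{sec::gen}

\begin{proof}[Proof of Theorem \ref{thm::B}]
We have $L=(1-\varepsilon/R)\pi^*A+(\varepsilon/R)L_R$ and $\varepsilon/R\leq f^{1/n}$. So the classes $\kappa'L\pm\pi^*K_M$ are nef for $\kappa'=\kappa/(1-f^{1/n})$. By Lemma \ref{lem::general} and \eqref{eq::basic},
$$\bigl|\nabla_{K_M}\|\mu\|\bigr|\leq C_1D,\qquad C_1=2n\kappa'.$$
From \eqref{eq::beta} and \eqref{eq::crude} we get $\beta(\mu)\geq H/n-(\kappa+C_1)D$. Put $\Lambda=n(\kappa+C_1+1)$. If $H\geq\Lambda D$, then $\beta(\mu)\geq D$. If $H\leq\Lambda D$ and $R\leq R_\Lambda$, Proposition \ref{prop::bounded} gives
\begin{equation}\label{eq::general}
\beta(\mu)\geq H''+\frac{H'}{2n}+\delta_\Lambda\omega D+\nabla_{K_M}\|\mu\|.
\end{equation}
This is at least $D$ when $\omega\geq\omega_1:=(C_1+1)/\delta_\Lambda$. So we can take $W=\omega_1A^n$.
\end{proof}

For Theorem \ref{thm::C} it remains to treat the case $H\leq\Lambda D$ and $\omega\leq\omega_1$. Here we compare $\mu$ with a measure on the base. After rescaling all the valuations by a rational factor we may assume $1\leq D\leq2$.

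\begin{lem}\label{lem::base}
Let $\delta>0$. If $R$ is small enough in terms of $(M,A)$, $f$ and $\delta$, then in the situation above there is a probability measure $\nu$ supported on the $v_j$ such that
$$\Ent_M(\nu)\leq H''+\delta\qquad\text{and}\qquad\nabla_{K_M}\|\nu\|_A\leq\nabla_{K_M}\|\mu\|_L+\delta.$$
\end{lem}

\begin{proof}
We use parameters $0<\tau\leq\tau_1\leq1$, to be chosen at the end. The letter $C$ denotes constants depending only on $(M,A)$ and $f$. The symbol $o(1)$ denotes quantities which tend to zero with $R$ for fixed parameters, uniformly in $\mu$, $\varepsilon$ and the points. Note that $1-L^n/A^n=\varepsilon\omega=o(1)$, and that $|\Omega'|=o(1)$ by \eqref{eq::crude} and \eqref{eq::measure}.

Write $a=(a_j)$, and let $\nu$ be a supergradient of the concave function $S(A,\cdot)$ at $b+\tau a$. It is a probability measure for which $b+\tau a$ is optimal. For $t\in[\tau/2,\tau]$, the normalized weights of $b+ta$ on the section ring of $A$ lie in $[-2C_{\tau/2},C]$, by \eqref{eq::eta} and \eqref{eq::alpha}. So Lemma \ref{lem::transform} gives $S(A,b+ta)=S''(b+ta)+o(1)$. Using the concavity of $S''$ and its supergradient $\mu''$ at $b$, we find
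$$\frac\tau2\Ent_M(\nu)\leq S(A,b+\tau a)-S\Bigl(A,b+\frac\tau2a\Bigr)\leq\frac\tau2H''+o(1).$$
This proves the first inequality.

For the second we apply \eqref{eq::derivative} to $\mu$ and to $\nu$, and we cut both integrals at $-\lambda_1$, where $\lambda_1=\max(4,2C_{\tau_1})$. The normalized weights of $b+\tau_1a$ are at least $-\lambda_1$, so
$$\int_{-\infty}^{-\lambda_1}q(\lambda)\,d\lambda\leq S(L,c+\tau_1a)-S(L,c)\leq\tau_1H.$$
The function $q$ attached to $(A,b+\tau a)$ is at most $q(\lambda)+\varepsilon\omega$, and it vanishes for $\lambda<-2C_\tau$. By Lemma \ref{lem::general} the range $\lambda\leq-\lambda_1$ thus contributes at most $C\tau_1+o(1)$ in absolute value to either derivative.

The remaining contributions are the derivatives at $t=0$ of $U(t)/(L+tK_M)^n$ and of $\bar U(t)/(A+tK_M)^n$, where
$$U(t)=\int_{-\lambda_1}^\infty V(L+tK_M,c,\lambda)\,d\lambda,\qquad\bar U(t)=\int_{-\lambda_1}^\infty V(A+tK_M,b+\tau a,\lambda)\,d\lambda.$$
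The two denominators differ by the constant $r\varepsilon^n=o(1)$. We have $U\leq\bar U$, because the first linear series is contained in the second. The numbers $U(0)$, $\bar U(0)$, $|U'(0)|$ and $|\bar U'(0)|$ are at most $C\lambda_1$, and $U(0)\geq(\lambda_1+S)L^n\geq A^n$ for $R$ small. Since $S(L,c+\tau a)-S(L,c)\leq\tau H$, Lemma \ref{lem::transform} also gives
$$\bar U(0)-U(0)\leq C\tau+o(1).$$

Let $t>0$ be small. The classes $P_\lambda$ are dominated by the pull-back of $A$. So by \cite[Corollary 3.4 and proof of Theorem A]{BFJ09},
$$\vol(P_\lambda-tK_M)\geq\vol(P_\lambda)-nt\,K_M\cdot\langle P_\lambda^{n-1}\rangle-Ct^2.$$
On the other hand the integrand of $\bar U$ is log-concave in $(t,\lambda)$, so $\bar U$ is log-concave by Pr\'ekopa's theorem. Hence, for a constant $C'$ which depends also on $\lambda_1$,
$$U(0)-tU'(0)-C't^2\leq U(-t)\leq\bar U(-t)\leq\bar U(0)-t\bar U'(0)+C't^2.$$
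It follows that $\bar U'(0)\leq U'(0)+2C't+(C\tau+o(1))/t$. Altogether
$$\nabla_{K_M}\|\nu\|_A-\nabla_{K_M}\|\mu\|_L\leq C\bigl(\tau_1+C't+\tau/t\bigr)+o(1).$$
We conclude by choosing $\tau_1$, $t$, $\tau$ and $R$ small, in this order.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm::C}]
By Theorem \ref{thm::known}(3) we have
\begin{equation}\label{eq::base}
(1-\delta_0)\Ent_M(\nu)+\nabla_{K_M}\|\nu\|_A\geq0\qquad\text{for all }\nu,
\end{equation}
with $\delta_0=0$. If $\Aut(M,A)$ is discrete, then $\Ent_M(\nu)\leq\beta(\nu)+C\|\nu\|_A$ is bounded by a fixed multiple of $\beta(\nu)$. In that case \eqref{eq::base} holds with some $0<\delta_0\leq1/(2n)$. Combining \eqref{eq::general}, Lemma \ref{lem::base}, \eqref{eq::base} and \eqref{eq::basic}, we get for $R$ small
$$\beta(\mu)\geq\delta_0H+\delta_\Lambda\omega D-2\delta\geq\Bigl(\delta_0\alpha+\frac{\delta_\Lambda W}{A^n}-2\delta\Bigr)D.$$
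In both cases of the statement one of $\delta_0$ and $W$ is positive. So the coefficient is positive for $\delta$ small, and $(\tilde M,L)$ is divisorially stable.
\end{proof}

\begin{ex}
Let $M=\mathbb P(F)$, where $F$ is a vector bundle of rank $n\geq2$ on a curve of genus at least two. If $F$ is not slope polystable, then no polarization of $M$ is cscK or asymptotically Chow polystable \cite{DVZ12}. Nevertheless, for any polarization $A$ and any large maximal set of points, $L_\varepsilon$ has both properties for all rational $\varepsilon$ with
$$(W/r)^{1/(n-1)}\leq\varepsilon\leq f^{1/n}R.$$
If $F$ is slope stable, then $(M,A)$ is cscK with discrete automorphism group, and by Theorem \ref{thm::C} the same holds for all rational $0<\varepsilon\leq f^{1/n}R$.
\end{ex}

\end{document}
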